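# Every Asplund space has a C¹ bump function and C¹ partitions of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Asplund space admits a Lipschitz $C^1$-smooth bump function and $C^1$-smooth partitions of unity. The proof combines the slowly decaying weights of Dantas, Hájek and Russo with a fixed-point argument that smooths all support functions simultaneously. The same gluing lemma shows that $C^k$-smooth norms are dense on every weakly compactly generated space that has one, and that $C^\infty$-smooth norms are dense on $C[0,\alpha]$ for every ordinal $\alpha$.

## 1. Introduction

All spaces are real, and smoothness is meant in the Fréchet sense. A Banach space is *Asplund* if each of its separable subspaces has separable dual. A *bump* is a nonzero real function with bounded support.

A space with a Fréchet differentiable bump is Asplund [EL]. Whether every Asplund space has such a bump is a long-standing problem. A second one asks whether a $C^k$ bump always yields $C^k$ partitions of unity. See [DGZ, HJ, GMZ] for both.

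The best previous results known to me need additional structure.

* Separable Asplund spaces have $C^1$ norms [DGZ], as do weakly countably determined Asplund spaces [F].
* A $C^k$ bump yields $C^k$ partitions of unity in separable spaces [BF], in weakly compactly generated (WCG) spaces [GTWZ], and in $C(K)$ spaces [HH].
* A space whose dual norm is locally uniformly rotund (LUR) has $C^1$ partitions of unity [V, H4].
* There are $C^\infty$ bumps on $C[0,\alpha]$ and on $C_0(T)$ for every tree $T$ [H2, H3], and on $C(K)$ for $\sigma$-discrete compact $K$ [HH].

Renorming cannot solve the general problem, since Haydon [H1] constructed an Asplund space with no equivalent Gâteaux smooth norm. We solve the first problem, and the case $k=1$ of the second.

**Theorem A.** *For a Banach space $X$ the following are equivalent.*

1. *$X$ is Asplund.*
2. *$X$ has a Fréchet differentiable bump.*
3. *$X$ has a Lipschitz $C^1$ bump.*
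4. *Every continuous seminorm is a uniform limit on $X$ of Lipschitz $C^1$ functions.*
5. *Every open cover of $X$ has a subordinate locally finite $C^1$ partition of unity.*
6. *Every continuous map from $X$ into a Banach space is a uniform limit of $C^1$ maps.*

In particular, $C(K)$ has these properties for every scattered compact $K$. Also, the Fréchet smooth variational principle of [DGZ, Chapter I], whose hypothesis is a Lipschitz Fréchet differentiable bump, holds in every Asplund space.

Our second result concerns the question from [DGZ] whether one $C^k$ norm suffices to approximate all equivalent norms by $C^k$ norms.

**Theorem B.** *Let $1\le k\le\infty$. Let $X$ be either a WCG space with an equivalent $C^k$ norm, or $C[0,\alpha]$ for an ordinal $\alpha$. Then every equivalent norm on $X$ is a limit of equivalent $C^k$ norms, uniformly on bounded sets.*

Such approximation was known for separable spaces [DFH, HT], and for $k=1$ when there is a dual LUR norm [DGZ]. It was also known for $c_0(\Gamma)$ [BS] and certain other polyhedral spaces [ST]. For the spaces in Theorem B, Hájek and Procházka [HP] constructed an approximable LUR norm, and noted that even the density of $C^1$ norms on $C[0,\alpha]$ was unknown. To my knowledge, Theorem B is also new for $\ell_2(\omega_1)$ with $k=2$.

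**Method.** The key idea of [DHR] is to give the pieces of a supremum bonuses that decay more slowly than the approximation errors. The supremum then becomes locally finite and can be smoothed. Related weights appear in [DFH, HT]. We multiply the bonuses by "marks", which play the role of the Talagrand operators of [Ta, H2].

Theorem A needs two further steps. First, fragmenting a weak\* compact set provides marks in any Asplund space, although they are not smooth. Second, these marks are themselves built from support functions and enter with small coefficients. We can therefore smooth them by the same construction, using a contraction.

## 2. Smooth maxima and slow weights

Fix a convex $C^\infty$ function $\rho:\mathbb R\to[0,\infty)$ with $\rho=0$ on $(-\infty,0]$, $\rho'>0$ on $(0,\infty)$, and $\rho(1)=1$.

Let $U\subset X$ be open, let $f:U\to\mathbb R$, and fix positive *widths* $(\eta_j)_{j\in J}$. A family $p=(p_j)_{j\in J}$ of functions on $U$ with a common Lipschitz constant is *admissible* if, for every $x\in U$:

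* **(a)** for each $t>0$, only finitely many $j$ satisfy $p_j(x)>f(x)+t$;
* **(b)** some $j$ satisfies $p_j(x)>f(x)+\eta_j$.

**Lemma 1.** *If $p$ is admissible, the equation*
$$\Psi(x,s):=\sum_{j\in J}\rho\Big(\frac{p_j(x)-s}{\eta_j}\Big)=1$$
*has a unique solution $s=M[p](x)$, with the following properties.*

1. *$f<M[p]\le\sup_jp_j$.*
2. *If $q$ is admissible with the same widths and $p_j(x)\le q_j(y)+c$ for all $j$, then $M[p](x)\le M[q](y)+c$.*
3. *Locally, $M[p]=\Phi(p_{j_1},\dots,p_{j_m})$, where $\Phi\in C^\infty(\mathbb R^m)$ has nonnegative partial derivatives with sum $1$.*
4. *If $U$ and all $p_j$ are convex, then $M[p]$ is convex.*

*Proof.* The function $\Psi(x,\cdot):\mathbb R\to[0,\infty]$ is nonincreasing. By (a), on $(f(x),\infty)$ it is locally a finite sum, with negative derivative wherever it is positive. It vanishes at $\sup_jp_j(x)<\infty$. For $j$ as in (b), it is at least $1$ at $p_j(x)-\eta_j>f(x)$. This gives existence, uniqueness, property 1, and
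$$\Psi(x,s)\le1\iff s\ge M[p](x).$$
This equivalence implies property 2 because $\rho$ is nondecreasing. It implies property 4 because $\Psi$ is then convex. By property 2, $M[p]$ is Lipschitz.

Fix $x$ and write $M[p](x)=f(x)+3t$. The set $F=\{j:p_j(x)>f(x)+t\}$ is finite and nonempty. For $y$ in a neighbourhood of $x$ and all $j\notin F$,
$$p_j(y)<f(x)+2t<M[p](y).$$
Thus $M[p](y)=\Phi((p_j(y))_{j\in F})$, where $\Phi$ is defined on $\mathbb R^F$ by
$$\sum_{j\in F}\rho\big((u_j-\Phi(u))/\eta_j\big)=1.$$
By the implicit function theorem, $\Phi$ is $C^\infty$ and $\partial_j\Phi=a_j/\sum_{l\in F}a_l$, where $a_j=\eta_j^{-1}\rho'((u_j-\Phi(u))/\eta_j)\ge0$. ∎

A *marked representation* of $f$ on $U$ is a family of pairs of functions $(f_i,\varphi_i)_{i\in I}$ such that:

* $f_i\le f$ and $0\le\varphi_i\le1$;
* $(\varphi_i(x))_{i\in I}\in c_0(I)$ for each $x\in U$;
* for each $x\in U$, some $i$ satisfies $f_i(x)=f(x)$ and $\varphi_i(x)>0$.

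Given $0<\varepsilon\le1$, put
$$\delta_n=\frac{\varepsilon}{8n},\qquad \eta_n=\frac{\varepsilon}{8n^2}\qquad(n\ge1).\tag{1}$$

**Lemma 2.** *Let $(f_i,\varphi_i)_{i\in I}$ be a marked representation of $f$. Suppose that the functions $p_{i,n}$ have a common Lipschitz constant and satisfy*
$$f_i+\delta_n\varphi_i-4\eta_n\le p_{i,n}\le f_i+\delta_n\varphi_i.\tag{2}$$
*Give $(i,n)$ the width $\eta_n$. Then $p$ is admissible and $f<M[p]\le f+\varepsilon$.*

*Proof.* We have $p_{i,n}(x)-f(x)\le\delta_n\varphi_i(x)$. The right side belongs to $c_0(I\times\mathbb N)$ and is at most $\varepsilon$. This gives (a) and the upper bound.

For (b), choose $i$ with $f_i(x)=f(x)$ and $\varphi_i(x)>0$. If $n>5/\varphi_i(x)$, then $\delta_n\varphi_i(x)>5\eta_n$, so $p_{i,n}(x)>f(x)+\eta_n$. ∎

## 3. Smoothing support functions

For a nonempty weak\* compact set $W\subset X^*$, write
$$h_W(x)=\max_{w\in W}w(x).$$
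Diameters refer to the dual norm. We use the following theorem of Namioka and Phelps [NP]; see also [DGZ, Section I.5].

> If $X$ is Asplund, every nonempty weak\* compact subset of $X^*$ has nonempty relatively weak\* open subsets of arbitrarily small diameter.

**Theorem 3.** *Let $X$ be Asplund. For every nonempty weak\* compact $W\subset X^*$ and every $\varepsilon>0$, there is a Lipschitz $C^1$ function $g$ with $|g-h_W|\le\varepsilon$ on $X$.*

### Step 1. A marked representation of $h_W$

For each nonempty weak\* compact $W$, fix the following decomposition. Put $W_0=W$. If $W_i\ne\emptyset$, choose a nonempty relatively weak\* open set $O_i\subset W_i$ with $\operatorname{diam}O_i\le\frac14\operatorname{diam}W$, and put $W_{i+1}=W_i\setminus O_i$. If $W$ is a singleton, this means $O_0=W$. At limit ordinals take intersections.

By compactness, the first empty set has a successor index $\mu+1$. For $i\le\mu$, let $S_i\subset W$ be the weak\* closure of $O_i$. The dual norm is weak\* lower semicontinuous, so
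$$\operatorname{diam}S_i\le\tfrac14\operatorname{diam}W.\tag{3}$$
Define
$$\varphi_i=\tanh\big(h_{W_i}-h_{W_{i+1}}\big)\quad(i<\mu),\qquad\varphi_\mu=1.$$

We claim that $(h_{S_i},\varphi_i)_{i\le\mu}$ is a marked representation of $h_W$ on $X$. Clearly $h_{S_i}\le h_W$ and $0\le\varphi_i\le1$. Since $i\mapsto h_{W_i}(x)$ is nonincreasing,
$$\sum_{i<\mu}\varphi_i(x)\le h_W(x)-h_{W_\mu}(x)<\infty.$$
This gives the $c_0$ condition.

Now fix $x$ and consider the nonempty weak\* compact set $F=\{w\in W:w(x)=h_W(x)\}$. The first $j$ with $F\cap W_j=\emptyset$ is not zero, and by compactness it is not a limit ordinal. Write $j=i+1$. Then $F$ meets $O_i$, so
$$h_{S_i}(x)=h_{W_i}(x)=h_W(x).$$
If $i<\mu$, the nonempty compact set $W_{i+1}$ misses $F$. Hence $h_{W_{i+1}}(x)<h_W(x)$ and $\varphi_i(x)>0$. If $i=\mu$, then $\varphi_i(x)=1$. The claim follows.

### Step 2. A contraction

Let $\mathcal G$ be the set of families $g=(g_{W,\varepsilon})$ of real functions on $X$, indexed by all nonempty weak\* compact $W\subset X^*$ and all $\varepsilon\in(0,1]$, such that
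$$\sup_X|g_{W,\varepsilon}-h_W|\le\varepsilon,\tag{4}$$
$$\operatorname{Lip}(g_{W,\varepsilon}-w)\le2\operatorname{diam}W\quad\text{for every }w\in W.\tag{5}$$
The family $g_{W,\varepsilon}=h_W$ belongs to $\mathcal G$. Both conditions pass to uniform limits, so $\mathcal G$ is complete under the metric
$$d(g,\tilde g)=\sup_{W,\varepsilon}\ \varepsilon^{-1}\sup_X|g_{W,\varepsilon}-\tilde g_{W,\varepsilon}|\le2.$$

Fix $g\in\mathcal G$ and an index $(W,\varepsilon)$. Put $D=\operatorname{diam}W$. Using the decomposition of $W$ and the numbers (1), define
$$\psi_{i,n}=\tanh\big(g_{W_i,\eta_n}-g_{W_{i+1},\eta_n}\big)\quad(i<\mu),\qquad\psi_{\mu,n}=1,$$
$$p_{i,n}=g_{S_i,\eta_n}+\delta_n\psi_{i,n}-2\eta_n.\tag{6}$$
By (4), and because $\tanh$ is $1$-Lipschitz,
$$\big|g_{S_i,\eta_n}+\delta_n\psi_{i,n}-h_{S_i}-\delta_n\varphi_i\big|\le\eta_n+2\delta_n\eta_n\le2\eta_n.$$
Thus (2) holds with $f_i=h_{S_i}$.

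Let $w\in W$. Choosing $v\in S_i$ and using (3) and (5), we get
$$\operatorname{Lip}(g_{S_i,\eta_n}-w)\le2\operatorname{diam}S_i+\|v-w\|\le\tfrac32D.$$
For $i<\mu$, apply (5) to $W_i$ and $W_{i+1}$ with one common functional from $W_{i+1}$. This gives $\operatorname{Lip}\psi_{i,n}\le4D$, which also holds for $i=\mu$. Since $\delta_n\le1/8$,
$$\operatorname{Lip}(p_{i,n}-w)\le2D.\tag{7}$$

Lemma 2 therefore applies, and we define
$$(Tg)_{W,\varepsilon}=M[p].$$
By that lemma, $Tg$ satisfies (4). By (7),
$$p_{i,n}(x)\le p_{i,n}(y)+w(x-y)+2D\|x-y\|$$
for all $i,n,x,y$. Lemma 1(2) transfers this inequality to $M[p]$, so $Tg$ satisfies (5). Hence $T$ maps $\mathcal G$ into itself.

If $\tilde p$ is built in the same way from $\tilde g\in\mathcal G$, then
$$|p_{i,n}-\tilde p_{i,n}|\le(\eta_n+2\delta_n\eta_n)\,d(g,\tilde g)\le\tfrac{\varepsilon}{4}\,d(g,\tilde g).$$
Lemma 1(2) gives $d(Tg,T\tilde g)\le\frac14d(g,\tilde g)$. By Banach's theorem, $T$ has a fixed point. From now on, $g$ denotes this fixed point.

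### Step 3. Measuring nonsmoothness

For a Lipschitz function $u:X\to\mathbb R$, put
$$\omega(u,x)=\inf\big\{\operatorname{Lip}\big((u-w)|_V\big):w\in X^*,\ V\text{ an open neighbourhood of }x\big\}.$$
For fixed $x$, this is a seminorm in $u$. We need two facts.

First, if $u_1,\dots,u_m$ are Lipschitz and $\Phi\in C^1(\mathbb R^m)$ is Lipschitz, then
$$\omega\big(\Phi(u_1,\dots,u_m),x\big)\le\sum_j|a_j|\,\omega(u_j,x),\tag{8}$$
where $a=\nabla\Phi(u_1(x),\dots,u_m(x))$. Indeed, write $\Phi(t)=a\cdot t+R(t)$. The gradient of $R$ is continuous and vanishes at $(u_j(x))_j$. Thus $R(u_1,\dots,u_m)$ has arbitrarily small Lipschitz constant on small neighbourhoods of $x$, which proves (8).

Second, if $\omega(u,x)=0$ for every $x$, then $u$ is $C^1$. To see this, fix $x$. Choose $w_m\in X^*$ and open sets $V_m\ni x$ with $\operatorname{Lip}((u-w_m)|_{V_m})\le1/m$. Comparison on $V_m\cap V_l$ gives $\|w_m-w_l\|\le1/m+1/l$. So $w_m$ converges to some $w$, and $u-w$ is $(2/m)$-Lipschitz on $V_m$. Hence $u$ is Fréchet differentiable at $x$, with $u'(x)=w$. This applies at every point, and $\|u'(y)-u'(x)\|\le2/m$ for $y\in V_m$. Thus $u'$ is continuous.

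### Step 4. The fixed point is smooth

Let $\beta\ge0$ be the least constant such that
$$\omega(g_{W,\varepsilon},x)\le\beta\operatorname{diam}W\quad\text{for all }W,\varepsilon,x.$$
By (5), it exists and $\beta\le2$.

Fix $W,\varepsilon,x$ and put $D=\operatorname{diam}W$. By (3), (6) and (8),
$$\omega(p_{i,n},x)\le\tfrac14\beta D+2\delta_n\beta D\le\tfrac12\beta D$$
for all $i,n$. Since $g_{W,\varepsilon}=M[p]$, Lemma 1(3) and (8) give
$$\omega(g_{W,\varepsilon},x)\le\tfrac12\beta D.$$
Consequently $\beta\le\beta/2$, so $\beta=0$. By Step 3, every $g_{W,\varepsilon}$ is $C^1$. Together with (4) and (5), this proves Theorem 3. ∎

## 4. Proof of Theorem A

**1 ⇒ 4.** By the Hahn–Banach and Alaoglu theorems, every continuous seminorm has the form $h_W$. Apply Theorem 3.

**4 ⇒ 3.** Take a Lipschitz $C^1$ function $g$ with $|g(x)-\|x\||\le1/4$ for all $x$. Fix a $C^\infty$ function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. Then $b=\chi\circ g$ is Lipschitz and $C^1$. It equals $1$ for $\|x\|\le1/4$ and $0$ for $\|x\|\ge1$.

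**3 ⇒ 2 ⇒ 1.** The first implication is trivial. The second is the classical result [EL]; see also [DGZ, Section II.5].

**4 ⇒ 5.** We first construct a tree of closed subspaces $Y_s$, indexed by finite sequences of ordinals. Put $Y_\emptyset=X$. If $Y_s$ is separable, $s$ is a leaf.

Otherwise, let $\kappa$ be the density of $Y_s$. Choose a dense set $\{y_\xi:\xi<\kappa\}$ in $Y_s$ and put $Z_\xi=\overline{\operatorname{span}}\{y_\zeta:\zeta<\xi\}$. The children of $s$ are the sequences $(s,\xi)$ with $\xi<\kappa$, and $Y_{(s,\xi)}=Z_{\xi+1}$. Each of these spaces has density less than $\kappa$. Define
$$\Delta_{(s,0)}=1,\qquad\Delta_{(s,\xi)}(x)=\operatorname{dist}(x,Z_\xi)-\operatorname{dist}(x,Z_{\xi+1})\quad(\xi\ge1).$$
These functions are nonnegative and $2$-Lipschitz, and
$$\sum_{\xi<\kappa}\Delta_{(s,\xi)}(x)\le1+\|x\|.\tag{9}$$

*Claim.* For each $x\in X$ and $r>0$, there is a leaf $s$ such that $\operatorname{dist}(x,Y_s)<r$ and $\Delta_t(x)>0$ for every nonempty initial segment $t$ of $s$.

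Suppose that $s$ is not a leaf and $\operatorname{dist}(x,Y_s)<r$. Take the least $\xi$ with $\operatorname{dist}(x,Z_{\xi+1})<r$. If $\xi\ge1$, then $Z_\xi$ is the closure of $\bigcup_{\zeta<\xi}Z_{\zeta+1}$, so $\operatorname{dist}(x,Z_\xi)\ge r$. In all cases, $\Delta_{(s,\xi)}(x)>0$. Start at the root and repeat this step. The densities strictly decrease, so we reach a leaf after finitely many steps. This proves the claim.

The distance to a subspace is a continuous seminorm. By condition 4, for each nonempty node $t$ and each $n\ge1$ there is a $C^1$ function $v_{t,n}$ with $|v_{t,n}-\Delta_t|\le1/(2n)$. Put $a_{t,n}=\rho(v_{t,n}-3/(2n))$. Then
$$\{\Delta_t>2/n\}\subset\{a_{t,n}>0\}\subset\{\Delta_t>1/n\}.$$
Let $A_{s,n}$ be the product of $a_{t,n}$ over the nonempty initial segments $t$ of $s$, including $s$ itself. The empty product is $1$.

If $a_{t,n}$ is nonzero somewhere on the ball $B(x,1/(4n))$, then $\Delta_t(x)>1/(2n)$. By (9), each node has only finitely many children $t$ with this property. By induction on $m$, only finitely many $A_{s,n}$ with $s$ of length $m$ are nonzero somewhere on this ball.

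For each leaf $s$, choose a dense sequence $(z_{s,j})_j$ in $Y_s$. With $b$ as above, define the nonnegative $C^1$ functions
$$u_{s,n,j,l}(x)=A_{s,n}(x)\,b\big(l(x-z_{s,j})\big)\qquad(n,j,l\ge1).$$
Fixing $n,j,l$ and the length of $s$ splits them into countably many families $\mathcal F_1,\mathcal F_2,\dots$, each with locally finite supports. Given $x$ and $l$, the claim with $r=1/(4l)$ provides $s,n,j$ with $u_{s,n,j,l}(x)>0$. The support of this function has diameter at most $2/l$.

The rest is standard; compare [To]. Given an open cover, retain only the functions whose support lies in a member of the cover. Their positivity sets still cover $X$. Put
$$\sigma_m=\sum_{r<m}\sum_{u\in\mathcal F_r}u,\qquad\tilde u=u\cdot\chi(m\sigma_m)\quad(u\in\mathcal F_m).$$
Fix $x$, and let $m$ be least such that $u(x)>0$ for some $u\in\mathcal F_m$. For this $u$ we have $\tilde u(x)=u(x)>0$. Moreover, $\sigma_{m+1}$ is bounded below by a positive constant on a neighbourhood of $x$. All $\tilde u$ from sufficiently late families vanish on that neighbourhood. Thus the $\tilde u$ form a locally finite family with positive sum. Dividing by that sum gives the partition of unity.

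**5 ⇒ 6.** Given a continuous map $F$, take a $C^1$ partition of unity $(u_i)$ subordinate to a cover by open sets on which $F$ has oscillation at most $\varepsilon$. Discard the zero functions and choose $x_i$ with $u_i(x_i)>0$. Then $\sum_iu_iF(x_i)$ is $C^1$ and within $\varepsilon$ of $F$.

**6 ⇒ 2.** Approximate the norm within $1/4$ and compose with $\chi$. ∎

## 5. Proof of Theorem B

Fix $k$. Let $\mathcal S(X)$ consist of the convex functions on $X$, bounded on bounded sets, that on every open ball are uniform limits of convex $C^k$ functions. These classes are stable under sums, positive multiples, uniform limits on bounded sets, and composition with bounded linear operators. They contain every $C^k$ norm: compose it with smooth convex nondecreasing approximations of $t\mapsto\max(t,0)$ that vanish near $0$.

An equivalent norm $f\in\mathcal S(X)$ is a limit of $C^k$ norms. Indeed, take a convex $C^k$ function $g$ within $\varepsilon<1/2$ of $f$ on $\{f<2\}$, and symmetrize it. The set $\{g\le1\}$ lies between $\{f\le1-\varepsilon\}$ and $\{f\le1+\varepsilon\}$. On its boundary, $g'(x)x\ge1-g(0)>0$. Its Minkowski functional is therefore a $C^k$ norm, by the implicit function theorem.

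For bounded $D\subset X^*$, write $q_D(x)=\sup_{v\in D}|v(x)|$, with $q_\emptyset=0$.

**Proposition 4.** *Let $X$ have an equivalent $C^k$ norm $N$, and let $\kappa$ be an uncountable cardinal. Assume the following.*

* **(P)** *There are uniformly bounded projections $(P_\xi)_{\xi\le\kappa}$ with $P_0=0$ and $P_\kappa=I$. Their ranges $X_\xi$ increase and have density at most $\max(|\xi|,\aleph_0)$. Each map $\xi\mapsto P_\xi x$ is continuous.*
* **(Q)** *$q_D\in\mathcal S(X)$ whenever $D$ is bounded and $|D|<\kappa$.*

*Then every equivalent norm, and hence every continuous seminorm, belongs to $\mathcal S(X)$.*

*Proof.* Let $\|\cdot\|$ be an equivalent norm with dual ball $W$. We may assume $N\ge\|\cdot\|$. Fix $\varepsilon>0$.

Since $X$ is Asplund, the Jayne–Rogers selection theorem [JR] gives norm-continuous maps $J_n:X\to X^*$ converging pointwise in norm to a map $J$ with $J(x)\in W$ and $J(x)(x)=\|x\|$. Put
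$$W_{n,y}=\{w\in W:\|w-J_n(y)\|\le\varepsilon/4\}.$$
Whenever this weak\* compact set is nonempty and $z\in X$, choose $v_{n,y,z}\in W_{n,y}$ maximizing evaluation at $z$.

For $\beta<\kappa$, choose a dense set $E_\beta\subset X_{\beta+1}$ of cardinality at most $\max(|\beta|,\aleph_0)$. Let $D_\xi$ consist of all $v_{n,y,z}$ with $y,z\in\bigcup_{\beta<\xi}E_\beta$. These sets increase, are continuous under unions at limit ordinals, and satisfy $|D_\xi|<\kappa$ for $\xi<\kappa$. Define
$$f_\xi(x)=q_{D_\xi}(x)+\varepsilon N(x-P_\xi x),\qquad H(x)=\max_{\xi\le\kappa}f_\xi(x).$$
The maximum exists because $\xi\mapsto f_\xi(x)$ is continuous. By (Q), $f_\xi\in\mathcal S(X)$ for $\xi<\kappa$. Also $H\le(1+C\varepsilon)\|\cdot\|$, with $C$ independent of $\varepsilon$.

Let $x\ne0$, and let $\xi$ be least with $x\in X_\xi$. The set $\bigcup_{\beta<\xi}E_\beta$ is dense in $X_\xi$. Hence there are $n$, $\beta<\xi$ and $y\in E_\beta$ such that $w=J(x)$ belongs to $W_{n,y}$. For $z\in E_\beta$ and $v=v_{n,y,z}$,
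$$\|x\|\le v(z)+w(x-z)=v(x)+(w-v)(x-z).$$
Letting $z\to P_{\beta+1}x$ gives
$$\|x\|\le q_{D_{\beta+1}}(x)+\tfrac\varepsilon2\|x-P_{\beta+1}x\|\le f_{\beta+1}(x).\tag{10}$$
In particular, $H\ge\|\cdot\|$.

We claim that some $\zeta<\kappa$ satisfies
$$P_{\zeta+1}x\ne P_\zeta x\quad\text{and}\quad H(x)\in\{f_\zeta(x),f_{\zeta+1}(x)\}.\tag{11}$$
If $H(x)=\|x\|$, equality holds throughout (10), which forces $P_{\beta+1}x=x$. Since $\beta<\xi$, we can take $\zeta=\beta$.

If $H(x)>\|x\|$, let $\zeta$ be the largest index with $f_\zeta(x)=H(x)$. It exists by continuity, and $\zeta<\kappa$ because $f_\kappa(x)\le\|x\|$. Then $f_{\zeta+1}(x)<f_\zeta(x)$, although $q_{D_{\zeta+1}}\ge q_{D_\zeta}$. Hence $P_{\zeta+1}x\ne P_\zeta x$. This proves (11).

Fix an open ball $U$ centred at $0$. Put $\varphi_\zeta(x)=cN(P_{\zeta+1}x-P_\zeta x)$, with $c>0$ so small that all $\varphi_\zeta\le1$ on $U$. We have $(\varphi_\zeta(x))_\zeta\in c_0(\kappa)$. Otherwise, $\xi\mapsto P_\xi x$ would be discontinuous at the supremum of an increasing sequence of indices.

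By (11), the pairs $(f_\zeta,\varphi_\zeta)$ and $(f_{\zeta+1},\varphi_\zeta)$, together with the constant pair $(0,1)$ for the point $x=0$, form a marked representation of $H$ on $U$. All these functions belong to $\mathcal S(X)$. We can therefore choose convex $C^k$ functions satisfying (2) on $2U$, for any prescribed accuracy parameter in (1). They are uniformly bounded on $2U$, so they have a common Lipschitz constant on $U$.

Lemmas 1 and 2 now show that $H\in\mathcal S(X)$. Letting $\varepsilon\to0$ completes the proof. ∎

We prove by induction on the density $\kappa$ that, for the spaces in Theorem B, all continuous seminorms belong to $\mathcal S(X)$. The separable case follows from the theorem of Hájek and Talponen [HT]: on a separable space with a $C^k$ norm, $C^k$ norms are dense. For uncountable $\kappa$, we verify (P) and (Q).

**WCG spaces.** We use two results of Amir and Lindenstrauss [AL]; see also [DGZ, Chapter VI]. First, $X$ has a projectional resolution of the identity, which gives (P). Second, for each $D\subset X^*$ there is a bounded projection $P$ with $P^*v=v$ for all $v\in D$ and $\operatorname{dens}PX\le\max(|D|,\aleph_0)$.

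The space $PX$ is WCG and has a $C^k$ norm. Since $q_D=(q_D|_{PX})\circ P$, the induction hypothesis gives (Q).

**Ordinal spaces.** Here $\kappa=|\alpha|$, and $C[0,\alpha]$ has a $C^\infty$ norm [H2]. Recall that an infinite subset of $[0,\alpha]$ has the same cardinality as its closure.

Every functional on $C[0,\alpha]$ is a countably supported measure. If $|D|<\kappa$, all members of $D$ are therefore supported in one nonempty closed set $A$ with $|A|<\kappa$. This set is homeomorphic to a compact ordinal interval, and $q_D$ factors through restriction to $C(A)$. Induction gives (Q).

For (P), enumerate $[0,\alpha)=\{\beta_\zeta:\zeta<\kappa\}$. For $\xi\ge1$, put
$$A_\xi=\overline{\{0\}\cup\{\beta_\zeta+1:\zeta<\xi\}},\qquad r_\xi(t)=\max(A_\xi\cap[0,t]).$$
Every nonzero limit ordinal in $A_\xi$ is a limit of smaller elements of $A_\xi$, so $r_\xi$ is a continuous retraction. Set $P_\xi x=x\circ r_\xi$ and $P_0=0$. These contractive projections have increasing ranges of the required densities, and $P_\kappa=I$.

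It suffices to check continuity in $\xi$ on the constants and the functions $1_{(\beta,\alpha]}$, since their span is dense. Constants are fixed for $\xi\ge1$. Further,
$$P_\xi1_{(\beta,\alpha]}=1_{[b_\xi,\alpha]},\qquad b_\xi=\min\{\beta_\zeta+1:\zeta<\xi,\ \beta_\zeta\ge\beta\},$$
where the function is $0$ if the set is empty. At a limit $\xi$, this function coincides with its value at all sufficiently large earlier indices. This proves (P), and Theorem B follows. ∎
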